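\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\gs}{g_{\mathrm{sph}}}
\newcommand{\geu}{g_{\mathrm{euc}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\cl}{\mathsf{c}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\hn}{\hat\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dimH}{\dim_{\mathcal H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The critical dimension in the singular Llarull theorem]
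{The critical dimension for Llarull's theorem with $L^\infty$ metric}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Llarull's rigidity theorem holds for $L^\infty$ metrics on closed spin $n$-manifolds which are smooth outside an arbitrary closed set of Hausdorff dimension at most $n-3+\frac2n$. The bound is optimal: above it the theorem fails, already for the identity map of the sphere and a Cantor set of singularities. The same examples identify the dimension threshold in the positive mass theorem for $L^\infty$ metrics.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Llarull \cite{Llarull} characterizes the round sphere by its scalar curvature: on a closed connected spin manifold of dimension $n\geq3$ with $\scal\geq n(n-1)$, every area non-increasing map to $\Sn$ of non-zero degree is an isometry. Gromov \cite[Section 3.9]{Gromov} asked which subsets can be deleted from the sphere without losing this rigidity. For a pair of antipodal points, nothing needs to be assumed about the metric near the deleted set, see \cite{BBHW,WangXie1}. Other sets have been studied in the following class of metrics, which also appears in a conjecture of Schoen \cite[Conjecture 1.5]{LiMantoulidis}.

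\begin{defn}
An $L^\infty$ metric on a closed manifold $M$ is a measurable symmetric $2$-tensor $g$ for which there are a smooth metric $g_0$ and a constant $\Lambda\geq1$ with
\begin{equation}\label{eqn:Lambda}
\Lambda^{-1}g_0\leq g\leq\Lambda g_0\quad\text{almost everywhere.}
\end{equation}
\end{defn}

Chu-Lee-Zhu \cite{ChuLeeZhu} proved Llarull's theorem for $L^\infty$ metrics whose singular set $\cS$ is finite. Wang-Xie \cite{WangXie2} treated simplicial complexes of codimension at least $\frac n2+1$ under a wrapping condition. The strongest result known to us is due to Wang-Wang-Xie \cite{WWX}, who allow any finite Lipschitz embedded simplicial complex of dimension at most $n-3$. In dimension $n-2$, cone angles larger than $2\pi$ give counterexamples \cite{WangXie2}. This leaves the following problem.

\begin{ques}\label{ques}
For which $d$ does Llarull's theorem hold for all $L^\infty$ metrics which are smooth outside a closed set of Hausdorff dimension at most $d$?
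\end{ques}

Recent work on related problems, following the weighted conformal blow-up of Brendle-Wang \cite{BrendleWang}, has singled out the number
$$d_n=n-3+\frac2n .$$
Singular sets of dimension less than $d_n$ do not affect the obstruction to positive scalar curvature on tori. This was shown by Bi-Zhu \cite{BiZhu} for Assouad dimension, and by Wang-Wang-Xie \cite{WWX} for Hausdorff dimension under a condition on fundamental groups. Khuri-Wang-Wang \cite{KWW} proved the positive mass inequality in the same range, and left open where in $[d_n,n-2]$ the true threshold lies. Bi-Zhu suggested $d_n$ as the natural value, on account of the horn $d\rho^2+\rho^{4/n}g_{\mathbb T^{n-1}}$, which however is not an $L^\infty$ metric.

We answer Question~\ref{ques} completely, including the critical case. Below, the distance of $g$ is the length distance of $(M\setminus\cS,g)$, extended to $M$ by continuity.

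\begin{thm}\label{intro-main}
Let $M^n$, $n\geq3$, be a closed connected spin manifold and let $\cS\subset M$ be a closed set with
$$\dimH\cS\leq n-3+\frac2n .$$
Let $g$ be an $L^\infty$ metric and $f:M\to\Sn$ a Lipschitz map of non-zero degree. Assume that on $M\setminus\cS$ both are smooth and
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(a)] $\scal_g\geq n(n-1)$;
\item[(b)] $|\Lambda^2\mathrm df|\leq1$.
\end{enumerate}
Then $f^*\gs=g$ on $M\setminus\cS$, and $f$ is a distance isometry. In fact it is enough that $\dimH\cS<d_n+\delta_0$, where $\delta_0>0$ depends only on $n$ and the constant in \eqref{eqn:Lambda}.
\end{thm}

No regularity or topological condition is placed on $\cS$ or on $f(\cS)$. As in the earlier singular results, $M$ is spin. For smooth metrics and distance non-increasing maps this assumption was removed in \cite{WWXZ}, and we do not address that direction. Above $d_n$ there is no comparison theorem at all.

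\begin{thm}\label{intro-example}
Let $(M^n,g_0)$, $n\geq3$, be a closed Riemannian manifold, let $d_n<d<n-1$ and let $A>0$. There are a Cantor set $\cS\subset M$ of Hausdorff and Minkowski dimension $d$ and an $L^\infty$ metric $g$, smooth outside $\cS$, such that $g\geq g_0$ and $\scal_g\geq A$ on $M\setminus\cS$.
\end{thm}

For the identity map of the sphere, the two theorems combine as follows.

\begin{cor}
For $n\geq3$ and $d\geq0$ the following are equivalent.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(a)] Whenever $\cS\subset\Sn$ is closed with $\dimH\cS\leq d$, the only $L^\infty$ metric which is smooth with $g\geq\gs$ and $\scal_g\geq n(n-1)$ on $\Sn\setminus\cS$ is $\gs$.
\item[(b)] $d\leq n-3+\frac2n$.
\end{enumerate}
\end{cor}

We also find that $d_n$ is the threshold on tori (Remark~\ref{rem:torus}) and in the problem of Khuri-Wang-Wang (Remark~\ref{rem:mass}), and that the $L^\infty$ assumption cannot be dropped even for finite sets (Remark~\ref{rem:finite}).

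As in \cite{LiMantoulidis,ChuLeeZhu,WWX,KWW}, our proof uses a Green type function $G$ which is large near $\cS$. We also use Callias operators, following Zhang \cite{Zhang}, Cecchini-Zeidler \cite{CecchiniZeidler} and \cite{WWX}. However, we do not make the metric complete, and we do not make $f$ constant near $\cS$. We smooth $g$ and $f$ with no control on curvature, and shield the smoothed region by a Callias potential proportional to a power of $G$. The power $\frac n{n-2}$ gives an exact sum of squares, which settles the case $\dimH\cS<d_n$. To reach and pass $d_n$, we show in Section~\ref{sec:hardy} that this sum of squares is coercive under \eqref{eqn:Lambda}. The examples come from a self-similar superharmonic conformal factor which vanishes on a Cantor set. They may be viewed as fractal versions of the zero area singularities of Bray-Jauregui \cite{BrayJauregui}.

\section{Conformal deformation of Callias operators}\label{sec:conf}

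In this section $M^n$ is a closed spin manifold, $n\geq3$, and $g$ is a \emph{smooth} metric satisfying \eqref{eqn:Lambda}. Distances and balls refer to $g_0$, while norms, derivatives and integrals refer to $g$. We put
$$a=\frac1{n-2},\qquad b=1+2a=\frac n{n-2},\qquad\text{so that}\quad d_n=n-2-\frac1b .$$

Let $\mathsf S$ be the spinor bundle, let $E_0,E_1$ be Hermitian bundles with metric connections, and let $\tau:E_0\to E_1$ be a smooth bundle map with $|\tau|\leq1$. We equip
$$W=(\mathsf S\otimes E_1)\oplus(\mathsf S\otimes E_0)$$
with the Clifford multiplication $\cl$ which is the usual one on the first summand and its negative on the second. Its Dirac operator satisfies $D^2=\nabla^*\nabla+\cR$. The endomorphism
$J=\left(\begin{smallmatrix}0&\tau\\ \tau^*&0\end{smallmatrix}\right)$
is self-adjoint and anticommutes with $\cl$, so $T=DJ+JD=\sum_i\cl(e_i)\nabla_iJ$ has order zero. We write $\la\cdot,\cdot\ra$ for the real part of the inner product. Since $D$ is symmetric, for every Lipschitz function $v$ we have
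\begin{equation}\label{eqn:flux}
2\int v\la D\psi,J\psi\ra=\int\big\la(\cl(\nabla v)J+vT)\psi,\psi\big\ra .
\end{equation}

Given a smooth function $G>0$ and constants $\lambda>0$, $0\leq\e\leq1$, set
$$Z=\nabla\log G,\qquad h=\lambda G^{b+\e},\qquad N=hJ-\cl(Z).$$
The endomorphisms $\sA(X,X')=\cl(X)\cl(X')+\la X,X'\ra$ are skew-adjoint, commute with $J$, and are antisymmetric in $X,X'$. Define
$$\hn_X=\nabla_X-a\sA(X,Z),\qquad \hat D=\sum_i\cl(e_i)\hn_i=D+(1+a)\cl(Z).$$
The metric connection $\hn$ is the spin connection of $G^{\frac4{n-2}}g$, see \cite{Hijazi}.

Finally, let $\omega:(0,\infty)\to(0,\infty)$ be smooth, non-decreasing and concave. We always evaluate $\omega$ and its derivatives at $t=1/G$, and we set
$$q=t\omega'/\omega\in[0,1],\qquad w=\omega G^2 .$$
The main case is $\omega(t)=t$, where $q=1$ and $w=G$.

\begin{lma}\label{lma:identity}
If $\chi$ is a Lipschitz section of $W$ and $\psi=\omega^{1/2}G^{1+a}\chi$, then
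\begin{equation}\label{eqn:identity}
\begin{split}
\int G^{-2a}\big|(D+\tfrac q2hJ)\psi\big|^2
={}&\int w\Big(|\hn\chi|^2+\frac{q^2}4|N\chi|^2\Big)\\
&+\int w\Big(\la\cR\chi,\chi\ra-\big(1+a-\tfrac q2\big)\frac{\Delta G}G|\chi|^2\Big)\\
&+\frac12\int qwh\big\la(\e\,\cl(Z)J+T)\chi,\chi\big\ra\\
&-\frac12\int\omega''\Big(|Z|^2|\chi|^2+h\la\cl(Z)J\chi,\chi\ra\Big).
\end{split}
\end{equation}
\end{lma}

\begin{proof}
By density we may take $\chi$ smooth. As $(n-1)a=1+a$,
$$|\hn\chi|^2=|\nabla\chi|^2+2a\la D\chi,\cl(Z)\chi\ra-aZ(|\chi|^2)+a(1+a)|Z|^2|\chi|^2 .$$
Pairing $D^2\chi=\nabla^*\nabla\chi+\cR\chi$ with $w\chi$ and using $\nabla w=(2-q)wZ$ gives
\begin{multline*}
\int w\big(|\nabla\chi|^2+\la\cR\chi,\chi\ra\big)\\
=\int w\Big(|D\chi|^2+(2-q)\la D\chi,\cl(Z)\chi\ra-\big(1-\tfrac q2\big)Z(|\chi|^2)\Big).
\end{multline*}
We combine these and integrate the terms $Z(|\chi|^2)$ by parts, using
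$$\dv(wZ)=(1-q)w|Z|^2+w\frac{\Delta G}G,\qquad \dv(qwZ)=qw\frac{\Delta G}G-\omega''|Z|^2 .$$
The result is
\begin{multline*}
\int w\la\hat D\chi,\hat D\chi-q\cl(Z)\chi\ra=-\frac12\int\omega''|Z|^2|\chi|^2\\
+\int w\Big(|\hn\chi|^2+\la\cR\chi,\chi\ra-\big(1+a-\tfrac q2\big)\frac{\Delta G}G|\chi|^2\Big).
\end{multline*}
Next, \eqref{eqn:flux} for the section $G^{1+a}\chi$ and the function $v=\lambda\omega'G^\e$ reads
$$\int w\la\hat D\chi,qhJ\chi\ra=\frac12\int h\big\la\big((\e qw-\omega'')\cl(Z)J+qwT\big)\chi,\chi\big\ra .$$
The sum of the last two formulas computes $\int w\la\hat D\chi,\hat D\chi+qN\chi\ra$. This proves the lemma, since
$(D+\frac q2hJ)\psi=\omega^{1/2}G^{1+a}(\hat D+\frac q2N)\chi$.
\end{proof}

Since $|Z||\chi|\leq|N\chi|+h|\chi|$, the term containing $\e$ can be estimated by
\begin{equation}\label{eqn:eps}
\tfrac12h\,|\la\cl(Z)J\chi,\chi\ra|\leq|N\chi|^2+h^2|\chi|^2 .
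\end{equation}
The next lemma says that a large potential allows us to cut a solution off at small cost.

\begin{lma}\label{lma:cutoff}
Let $B(x_i,r_i)$ be finitely many balls such that $r=\max r_i$ is sufficiently small in terms of $\Lambda$ and $\sup|T|$. Let $H\geq0$ be a continuous function and $\psi$ a $C^1$ section such that
$$J^2=1,\qquad H\geq\tfrac12r_i^{-1}\log^2r_i,\qquad (D+HJ)\psi=0$$
on each $B(x_i,3r_i)$. Then there is a Lipschitz function $0\leq\eta\leq1$, equal to $0$ on $\bigcup B(x_i,r_i)$ and to $1$ outside $\bigcup B(x_i,2r_i)$, with
$$\int|\nabla\eta|^2|\psi|^2\leq\frac{4\Lambda}{\log^2r}\int H|\psi|^2 .$$
\end{lma}

\begin{proof}
Let $s_i=\dist(\cdot,x_i)/r_i$ and $v=\max_ir_i^{-(3-s_i)_+}-1$. At almost every point of $\{v>0\}$, an index $i$ realizing the maximum satisfies $s_i<3$ and
$$|\nabla v|\leq\Lambda^{1/2}r_i^{-1}|\log r_i|(1+v)\leq\tfrac12H(1+v).$$
Also $|T|\leq\frac12H$ there. So \eqref{eqn:flux} gives $2\int vH|\psi|^2\leq\int(1+v)H|\psi|^2$, that is,
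$$\int(1+v)H|\psi|^2\leq2\int H|\psi|^2 .$$
Take $\eta=\min_i\min\{1,(s_i-1)_+\}$. At almost every point with $\nabla\eta\neq0$ there is $i$ with $s_i\leq2$ and $|\nabla\eta|^2\leq\Lambda r_i^{-2}$. There $1+v\geq r_i^{-1}$, and hence $|\nabla\eta|^2\leq2\Lambda(\log r)^{-2}(1+v)H$.
\end{proof}

\section{An improved Hardy inequality}\label{sec:hardy}

This section is needed only when $\dimH\cS\geq d_n$. We keep the set-up of Section~\ref{sec:conf} and write
$$e(\chi)=|\hn\chi|^2+|N\chi|^2 .$$
After multiplying $g$ and $g_0$ by a large constant, we may assume that
\begin{equation}\label{eqn:charts}
\text{every unit ball has normal coordinates with }\tfrac12\geu\leq g_0\leq2\geu .
\end{equation}

\begin{prop}\label{prop:hardy}
There are $\e_0,C_0>0$, depending only on $n$ and $\Lambda$, with the following property. Let $W=\mathsf S\oplus\mathsf S$, $\tau=1$ and $\e\leq\e_0$. Let $F$ be a finite union of balls $B(x_i,r_i)$, and suppose that
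\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $\scal_g\geq0$ outside $F$;
\item[(ii)] $h\geq r_i^{-1}\log^2r_i$ on each $B(x_i,3r_i)$;
\item[(iii)] $\Delta G\leq0$ on each unit ball which meets $\{h\geq1\}$.
\end{enumerate}
Then every Lipschitz section $\chi$ vanishing on $F$ satisfies
$$\int Gh^2|\chi|^2\leq C_0\int_{\{h\geq1\}}G\,e(\chi)+C_0\int Gh|\chi|^2 .$$
\end{prop}

If the inequality failed, a blow-up would produce an almost $\hn$-parallel spinor which is almost annihilated by $N$, as on the horn mentioned in the introduction. We rule this out by solving a second Dirac equation, whose source is built from that spinor and a Euclidean cut-off function.

\begin{proof}
Let $A_k=\{2^k\leq h<2^{k+1}\}$ and $A_k^*=A_{k-1}\cup A_k\cup A_{k+1}$. By \eqref{eqn:charts}, for each $k\geq1$ we can cover $M$ by balls $B$ of radius $2^{-k}$ such that, for $1\leq j\leq k$, the dilated balls $jB$ have multiplicity at most $Kj^n$, where $K=K(n)$. We say that $(\mathrm H_{j,k})$ holds if
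$$\int_{B\cap A_k}h^2|\chi|^2\leq\frac1{16K}\int_{B\cap A_k^*}h^2|\chi|^2+j\int_{jB\cap\{h\geq2^k/j\}}e(\chi)$$
for all balls $B$ of radius $2^{-k}$ and all Lipschitz $\chi$ vanishing on $F$. This is trivially true for large $k$, as $h$ is bounded.

Let $G_k$ be the value of $G$ corresponding to $h=2^k$, and let $m_k=\int_{A_k}Gh^2|\chi|^2$. Summing $(\mathrm H_{j,k})$ over the cover gives
$$m_k\leq\tfrac14(m_{k-1}+m_k+m_{k+1})+2Kj^{n+1}G_k\int_{\{h\geq2^k/j\}}e(\chi).$$
Moreover $\sum_{2^k\leq jh}G_k\leq C(n)jG$. So if $(\mathrm H_{j,k})$ holds for all $k\geq l$, where $l\geq j$, then
\begin{equation}\label{eqn:sum}
\int_{\{h\geq2^l\}}Gh^2|\chi|^2\leq\int_{A_{l-1}}Gh^2|\chi|^2+Cj^{n+2}\int_{\{h\geq2^l/j\}}G\,e(\chi).
\end{equation}
Taking $l=j$, we see that the proposition follows from the next claim.

\medskip
\noindent{\it Claim.} There is $j=j(n,\Lambda)$ such that, if $\e\leq j^{-n-3}$, then $(\mathrm H_{j,k})$ holds for all $k\geq j$.
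\medskip

Suppose not. For each $j$ choose a counterexample, and let $k\geq j$ be the \emph{largest} index for which $(\mathrm H_{j,k})$ fails, say for $B$ and $\chi$. We omit $j$ from the notation. Multiply $g,g_0$ by $4^k$, $h$ by $2^{-k}$, and $G$ by a constant so that $h=G^{b+\e}$, and use normal coordinates in which $B=B_1\subset\Rn$. For each fixed $R$ and large $j$, the metric $g$ is uniformly equivalent to $\geu$ on $B_R$, and $\Delta G\leq0$ there. Condition (ii) persists for the balls whose new radius is less than $1$. By the maximality of $k$, \eqref{eqn:sum} holds with $l=1$ for all Lipschitz sections vanishing on $F$. After normalizing $\chi$,
\begin{equation}\label{eqn:fail}
\int_{B_1\cap A_0}h^2|\chi|^2=1,\quad\int_{B_1\cap A_0^*}h^2|\chi|^2\leq16K,\quad\int_{B_j\cap\{h\geq1/j\}}e(\chi)\leq\frac1j .
\end{equation}

We will use two large parameters $L$ and $R$. All estimates below are for $j$ large in terms of $L,R$, and $o(1)$ refers to $j\to\infty$ with $L,R$ fixed. Constants $c,C>0$ do not depend on $j$, and depend on $L,R$ only when this is indicated.

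\medskip
{\it Step 1. An almost parallel spinor.} We have
$$|\nabla|\chi||\leq|\hn\chi|,\qquad \big||Z|-h\big|\,|\chi|\leq|N\chi|.$$
Let $\gamma$ be a cut-off function supported in $(\frac12,4)$ and equal to $1$ on $[1,2]$. By \eqref{eqn:fail}, $\gamma(h)|\chi|$ is bounded in $W^{1,2}(B_1)$, and its $L^2$ norm is bounded below. The Sobolev and H\"older inequalities give
\begin{equation}\label{eqn:measure}
|B_1\cap A_0^*|\geq c .
\end{equation}
By the weak Harnack inequality \cite[Theorem 8.18]{GT}, $G\geq c_R$ on $B_R$. Hence $\int_{B_R}e(\chi)\to0$. Also, $\dv Z\leq-|Z|^2$ implies
\begin{equation}\label{eqn:log}
\int|Z|^2v^2\leq4\int|\nabla v|^2\quad\text{for }v\in W^{1,2}_0(B_{2R}),\qquad\text{so}\quad\int_{B_R}|Z|^2\leq C_R .
\end{equation}

Let $m$ be the mean of $|\chi|$ on $B_1$. By the Poincar\'e inequality, $|\chi|-m\to0$ in $L^2(B_R)$. Then $c\leq m\leq C$ by \eqref{eqn:fail} and \eqref{eqn:measure}. Put
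$$\xi=J\chi/\max\{m,|\chi|\}.$$
Then $|\xi|\leq1$. Since $J$ is $\hn$-parallel and $(hJ+\cl(Z))J=JN$, on each $B_R$ we have
\begin{equation}\label{eqn:xi}
\begin{gathered}
|\xi|\to1\ \text{ and }\ |Z|-h\to0\quad\text{in measure},\\
\hn\xi\to0\ \text{ and }\ (hJ+\cl(Z))\xi\to0\quad\text{in }L^2 .
\end{gathered}
\end{equation}
By bounded convergence, for all $p<\infty$,
\begin{equation}\label{eqn:Lp}
\|(h-|Z|)_+\|_{L^p(B_R\cap\{G\leq4L\})}\to0 .
\end{equation}
Together with \eqref{eqn:log} and Chebyshev's inequality, these facts give, for $L\geq1$,
\begin{equation}\label{eqn:hL2}
\int_{B_R\cap\{G\leq4L\}}h^2\leq C_R,\qquad|B_R\cap\{G\geq L\}|\leq C_RL^{-2b}.
\end{equation}
Finally, $\xi=0$ on $F$, while $|\xi|\to1$ in measure on $B_{R+1}$. So the largest radius among the balls $B(x_i,r_i)$ which meet $B_R$ tends to zero.

\medskip
{\it Step 2. Three estimates for $G$.} The first is
\begin{equation}\label{eqn:Glow}
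G\geq c(1+|x|)^{-1/b}\quad\text{on }B_{2R}.
\end{equation}
Indeed, $\rho=(h^{-1}-2)_+$ is subharmonic, vanishes on $A_0^*$, and satisfies $|\nabla\rho|\leq(b+\e)|Z|/h$. By Step 1 it is locally bounded in $W^{1,2}$, and $|Z|/h\to1$ in $L^1_{\mathrm{loc}}$. After passing to a subsequence, $\rho$ converges in $L^2_{\mathrm{loc}}(\Rn)$ to a $C$-Lipschitz function, which has a zero in $B_1$ by \eqref{eqn:measure}. The local maximum principle \cite[Theorem 8.17]{GT} on unit balls gives $\rho\leq C(1+|x|)$ on $B_{2R}$, and \eqref{eqn:Glow} follows.

Fix a smooth non-increasing function $\zeta_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $L\geq4$ let $\zeta=\zeta_0(G/L)$. The second estimate is that there are $R_0$ and $\varphi\in C_c^\infty(B_{2R_0})$, independent of $j,L,R$, with
\begin{equation}\label{eqn:mass}
\int\zeta\varphi\la\nabla\varphi,\nabla G\ra\geq c_*>0 .
\end{equation}
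The function $\Gamma=\int_0^G\zeta_0(s/L)\,ds$ is positive and superharmonic, and it equals $G$ on $A_0^*$. By \eqref{eqn:measure} and \eqref{eqn:xi}, $\|\nabla\Gamma\|_{L^1(B_1)}\geq c$. Let $\Gamma_0$ be the harmonic function on $B_{R_0}$ with the boundary values of $\Gamma$. Then $0<\Gamma_0\leq\Gamma$, so $\inf_{B_1}\Gamma_0\leq4$. The Harnack, H\"older and Caccioppoli estimates give $\|\nabla\Gamma_0\|_{L^1(B_1)}\leq CR_0^{-\alpha}$, with $C$ and $\alpha>0$ depending only on $n,\Lambda$. Fix $R_0$ so large that $\|\nabla(\Gamma-\Gamma_0)\|_{L^1(B_1)}\geq c/2$. The estimate for the Dirichlet problem with $L^1$ data \cite[Section 5]{LSW} states that
$$\|\nabla(\Gamma-\Gamma_0)\|_{L^1(B_{R_0})}\leq C(n,\Lambda,R_0)\|\Delta\Gamma\|_{L^1(B_{R_0})}.$$
The left side of \eqref{eqn:mass} equals $\frac12\int\varphi^2|\Delta\Gamma|$, so any $\varphi$ equal to $1$ on $B_{R_0}$ will do.

From now on $R\geq3R_0$ and $Q=B_{2R_0}\cap\{G<2L\}$. The third estimate is that every Lipschitz function $v\geq0$ with compact support in $B_{2R}$ satisfies
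\begin{equation}\label{eqn:trace}
\int_Q\big(G^2+G^{1+b}+L^aG^2|\nabla\zeta|\big)v\leq C\|v\|_*,
\end{equation}
where $\|v\|_*^2=\int\min\{G,2L\}^2|\nabla v|^2$. Since $2/b<n-2$, we have Hardy's inequality
$$\int(1+|x|)^{-2-2/b}v^2\leq C\int(1+|x|)^{-2/b}|\nabla v|^2 .$$
With \eqref{eqn:Glow} it gives $\|v\|_{L^2(B_{3R_0})}\leq C\|v\|_*$. Let $\varphi_1$ be a cut-off function supported in $B_{3R_0}$ and equal to $1$ on $B_{2R_0}$. Testing $\Delta G\leq0$ with $\varphi_1^2(G^{-a}-(2L)^{-a})_+v$ yields
$$a\int_{\{G<2L\}}\varphi_1^2G^{1-a}|Z|^2v\leq\int_{\{G<2L\}}G^{1-a}|Z|\big(\varphi_1^2|\nabla v|+2\varphi_1|\nabla\varphi_1|v\big).$$
We apply Young's inequality to the last term and use $G\geq c$ on $B_{3R_0}$. By \eqref{eqn:log} and \eqref{eqn:hL2},
$$\int_QG^{1-a}|Z|^2v\leq C\int_{B_{3R_0}\cap\{G<2L\}}\big(|Z|\,G|\nabla v|+hv\big)\leq C\|v\|_* .$$
By \eqref{eqn:Lp}, the same bound holds with $|Z|^2+h^2$ in place of $|Z|^2$. This implies \eqref{eqn:trace}, because on $Q$ we have $G^2+G^{1+b}\leq CG^{1-a}h^2$, and where $\nabla\zeta\neq0$ we have $G\geq L$ and
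$$G^2|\nabla\zeta|\leq CG^2|Z|\leq CG^{1-2a}h|Z|\leq CL^{-a}G^{1-a}h|Z| .$$

\medskip
{\it Step 3. An auxiliary Dirac equation.} Choose $\omega$ with $\omega(t)=3Lt$ for $t\leq\frac1{4L}$ and $\omega(t)=1$ for $t\geq\frac1{2L}$. Then $q=1$ on $\{G\geq4L\}$, $q=0$ and $w=G^2$ on $\{G\leq2L\}$, and
$$G\min\{G,2L\}\leq w\leq3LG .$$
Let $H=\frac q2h+R^{-1}$. Since $T=0$, \eqref{eqn:flux} shows that $\int\la(D+HJ)\psi,J\psi\ra=\int H|\psi|^2$ for all $\psi$. So the self-adjoint elliptic operator $D+HJ$ on $M$ is invertible, and there is a $C^1$ solution of
$$(D+HJ)\psi=\theta:=G^{1+a}\zeta\,\cl(\nabla\varphi)\xi .$$
Consider the balls $B(x_i,r_i)$ which meet $B_{2R}$. Their radii tend to zero, so by (ii) we have $G\geq4L$, $\theta=0$ and $H\geq h/2$ on the tripled balls. Let $\eta$ be the function given by Lemma~\ref{lma:cutoff} for these balls, multiplied by a cut-off function which is supported in $B_{2R}$, equals $1$ on $B_R$ and has gradient at most $C/R$. Then $\eta=1$ on $Q$. Define $\chi_1$ by $\eta\psi=\omega^{1/2}G^{1+a}\chi_1$. It vanishes on $F$. Set
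\begin{gather*}
Y^2=\int w\Big(|\hn\chi_1|^2+\frac{q^2}4|N\chi_1|^2\Big),\qquad I=\int H|\psi|^2,\\
P^2=\int G^{-2a}|\theta|^2=\int G^2\zeta^2|\nabla\varphi|^2|\xi|^2 .
\end{gather*}
We have $P\leq C$ by \eqref{eqn:hL2}. By \eqref{eqn:trace} with $v=|\chi_1|$,
\begin{equation}\label{eqn:I}
0\leq I=\int_QG^{1+b}\zeta\la\cl(\nabla\varphi)\xi,J\chi_1\ra\leq CY .
\end{equation}

We apply \eqref{eqn:identity} to $\chi_1$. The first line on the right is $Y^2$, and the second is non-negative. In the fourth, $\omega''\leq0$ is supported in $\{G\leq4L\}$, and $|Z|^2-h|Z|\geq-h(h-|Z|)_+$. Since $w\geq c_R$ on $B_{2R}$, the Sobolev inequality and \eqref{eqn:Lp} with $p=n/2$ show that this line is at least $-o(1)Y^2$. For the third line, note that
$$\int G\,e(\chi_1)+\int_{\{h<2\}}Gh^2|\chi_1|^2\leq C_{L,R}Y^2 ,$$
where on $\{G<4L\}$ we used $|N\chi_1|^2\leq C_L(1+|Z|^2)|\chi_1|^2$ and \eqref{eqn:log}. By \eqref{eqn:eps} and \eqref{eqn:sum} with $l=1$, the third line has absolute value at most $C_{L,R}\,\e j^{n+2}Y^2=o(1)Y^2$.

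On the left side of \eqref{eqn:identity} we have
$$(D+\tfrac q2hJ)(\eta\psi)=\theta+\cl(\nabla\eta)\psi-R^{-1}\eta J\psi .$$
By \eqref{eqn:Glow}, $G^{-2a}\leq CR^{2/n}$ on $B_{2R}$. Using $\int|\psi|^2\leq RI$ and Lemma~\ref{lma:cutoff}, we conclude that
$$(1-o(1))Y\leq P+C\big(R^{\frac2n-1}I\big)^{1/2}.$$
Let $\delta$ stand for any quantity such that $\limsup_{j\to\infty}|\delta|$ tends to zero as $L,R\to\infty$. In view of \eqref{eqn:I}, we have proved
\begin{equation}\label{eqn:Y}
Y\leq C,\qquad Y^2\leq P^2+\delta .
\end{equation}

\medskip
{\it Step 4. The contradiction.} We show that $\chi_1$ is close to $\varphi\xi$. Consider the vector field $X=\sum_i\la\chi_1,\sA(e_i,\nabla\varphi)\xi\ra e_i$. The symmetry of $\nabla^2\varphi$ and the relation
$$\sum_i[\sA(e_i,\nabla\varphi),\sA(e_i,Z)]=2(n-2)\sA(\nabla\varphi,Z)$$
give
\begin{equation*}
\begin{split}
G^{-2}\dv(G^2X)={}&\la\hn\chi_1,\mathrm d\varphi\otimes\xi\ra-\la\hat D\chi_1,\cl(\nabla\varphi)\xi\ra\\
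&+\sum_i\la\chi_1,\sA(e_i,\nabla\varphi)\hn_i\xi\ra .
\end{split}
\end{equation*}
Multiply by $G^2\zeta$ and integrate. The left side contributes $O(L^{-a})$ by \eqref{eqn:trace}, and the last term contributes $o(1)$ by \eqref{eqn:xi}. On $Q$ the equation for $\psi$ reads $\hat D\chi_1=\zeta\cl(\nabla\varphi)\xi-R^{-1}J\chi_1$. Using \eqref{eqn:trace} once more, we get
$$\int G^2\zeta\la\hn\chi_1,\mathrm d\varphi\otimes\xi\ra=P^2+\delta .$$
Hence by \eqref{eqn:Y},
$$\int w\,|\hn\chi_1-\zeta\,\mathrm d\varphi\otimes\xi|^2\leq Y^2-P^2+\delta\leq\delta .$$
The function $v=|\chi_1-\varphi\xi|$ satisfies
$$|\nabla v|\leq|\hn\chi_1-\zeta\,\mathrm d\varphi\otimes\xi|+(1-\zeta)|\nabla\varphi|+|\varphi||\hn\xi| .$$
By \eqref{eqn:hL2}, the middle term contributes at most $CL^{2-2b}$ to $\|v\|_*^2$. So $\|v\|_*\leq\delta$, and \eqref{eqn:trace} allows us to replace $\chi_1$ by $\varphi\xi$ in \eqref{eqn:I}. Since $G^b/h\to1$ uniformly on $Q$, we obtain from \eqref{eqn:log}, \eqref{eqn:xi} and \eqref{eqn:mass} that
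\begin{equation*}
\begin{split}
0\leq I&=\int G\zeta\varphi\la\cl(\nabla\varphi)\xi,hJ\xi\ra+\delta\\
&=-\int\zeta\varphi\la\nabla\varphi,\nabla G\ra+\delta\leq-c_*+\delta .
\end{split}
\end{equation*}
This is impossible when $L,R$ and then $j$ are large. The claim and the proposition follow.
\end{proof}

\section{Llarull's theorem up to the critical dimension}

As in \cite{ChuLeeZhu}, let $\sigma_f=\sum_{i\neq j}\mu_i\mu_j$, where $\mu_i$ are the singular values of $\mathrm df$. We will use the following standard consequence of general position. If $\Sigma$ is a closed subset of a smooth Riemannian $n$-manifold and $\mathcal H^{n-2}(\Sigma)=0$, then curves and discs can be pushed off $\Sigma$ by $C^1$-small perturbations. So deleting $\Sigma$ preserves connectedness, simple connectedness and the length distance.

Theorem~\ref{intro-main} will follow from a scale invariant statement.

\begin{thm}\label{thm:extremal}
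There is $\delta_0=\delta_0(n,\Lambda)\in(0,n-2-d_n)$ with the following property. Let $M^n$, $n\geq3$, be closed, connected and spin, let $g$ satisfy \eqref{eqn:Lambda}, and let $f:M\to\Sn$ be Lipschitz of non-zero degree. Suppose that $f,g$ are smooth and $\scal_g\geq\sigma_f$ outside a closed set $\cS$ with $\dimH\cS<d_n+\delta_0$. Then $\scal_g\equiv\sigma_f$ on $M\setminus\cS$.
\end{thm}

\begin{proof}
Fix $\e\in(0,\e_0]$ with $\e(1+2C_0)\leq\frac18$. Put $\beta=b+\e$ and $\delta_0=\frac1b-\frac1\beta$, and choose $d$ with
\begin{equation}\label{eqn:d}
\dimH\cS<d<n-2-\frac1\beta .
\end{equation}
(If $\dimH\cS<d_n$, one can take $\e=0$, and then Proposition~\ref{prop:hardy} is not used.)

Suppose that the conclusion fails. We may assume $\cS\neq\emptyset$. Choose a non-zero function $V\in C_c^\infty(M\setminus\cS)$ with $0\leq4V\leq\scal_g-\sigma_f$. By scaling, we may assume that \eqref{eqn:charts} holds and $\dist(\operatorname{supp}V,\cS)\geq5$. The compact set $f(\cS)$ has measure zero. So there are a ball $O\subset\Sn$ and a neighborhood $U$ of $\cS$ with $f(\overline U)\cap\overline O=\emptyset$.

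Take a sequence, indexed by $\nu$, of finite covers of $\cS$ by open balls $B(x_i,r_i)$ centered on $\cS$ such that $\sum_ir_i^d\to0$. Let $F_\nu$ be the union of the balls in the $\nu$-th cover. Interpolating between $g$ and $g_0$, we find a smooth metric $g_\nu$ which satisfies \eqref{eqn:Lambda} and equals $g$ outside a compact subset of $F_\nu$. Interpolating between $f$ and a sufficiently fine mollification of $f$, we find smooth maps $f_\nu:M\to\Sn$ which equal $f$ outside a compact subset of $F_\nu$, are uniformly Lipschitz, and converge uniformly to $f$. For large $\nu$ we have $\deg f_\nu\neq0$ and $f_\nu(U)\cap O=\emptyset$. From now on we work with $g_\nu$ and $f_\nu$.

Let $\phi_i\geq0$ be smooth, supported in $B(x_i,r_i)$ and of integral one. Define $G$ by
$$(-\Delta+V)(G-1)=\sum_ir_i^d\phi_i .$$
Then $G\geq1$ and $\Delta G\leq V(G-1)$. Since $\int V(G-1)=\sum r_i^d\to0$ and $M\setminus\cS$ is connected, the Harnack inequality shows that $G\to1$ locally uniformly on $M\setminus\cS$. The Dirichlet Green function of $B(x_i,1)$ is at least $c(n,\Lambda)\dist(x,y)^{2-n}$ for $x,y\in B(x_i,\frac12)$, see \cite[Section 7]{LSW}. By comparison,
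$$G\geq c\,r_i^{d+2-n}\quad\text{on }B(x_i,3r_i).$$

Fix $\lambda\in(0,\frac12)$ and let $h=\lambda G^\beta$. Below, $C$ is independent of $\lambda$ and $\nu$, the index $\nu$ is large in terms of $\lambda$, and $o(1)$ refers to $\nu\to\infty$. By \eqref{eqn:d} we have $\beta(n-2-d)>1$, so condition (ii) of Proposition~\ref{prop:hardy} holds. The set $\{h\geq1\}$ lies in $U$ and within distance $1$ of $\cS$, so (iii) holds. Condition (i) holds because $\sigma_f\geq0$.

Proposition~\ref{prop:index} provides $E_0,E_1,\tau$ and a section $\psi$ with
$$(D+\tfrac12hJ)\psi=0,\qquad\int|\psi|^2=1 .$$
Here $\tau$ is unitary on $U$, $|\nabla\tau|\leq C$, and $\cR\geq V$ outside $F_\nu$. By \eqref{eqn:flux} with $v=1$ we have $\int h|J\psi|^2\leq C$. As $h<1$ outside $U$,
\begin{equation}\label{eqn:hpsi}
\int h|\psi|^2\leq C_1
\end{equation}
with $C_1$ independent of $\lambda$ and $\nu$. Lemma~\ref{lma:cutoff} gives a function $\eta$ vanishing on $F_\nu$ with $\int|\nabla\eta|^2|\psi|^2=o(1)$. We apply Lemma~\ref{lma:identity} with $\omega(t)=t$ to $\chi=G^{-b/2}\eta\psi$. Using \eqref{eqn:eps} and $\Delta G\leq o(1)$, we get
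\begin{equation}\label{eqn:main}
\begin{split}
\int G\big(\tfrac14e(\chi)+V|\chi|^2\big)\leq{}&\e\int G\big(e(\chi)+h^2|\chi|^2\big)\\
&+C\int Gh|\chi|^2+o(1).
\end{split}
\end{equation}

Over $U$, the map $\tau$ identifies $(W,\cl,J)$ with a sum of copies of the bundle in Proposition~\ref{prop:hardy}, and the two connections differ by a form of norm at most $C$. We apply that proposition to the components of $\chi$, after multiplying by a cut-off function which is supported in $U$ and equals $1$ near $\{h\geq1\}$. Since $h^2\leq h$ outside $\{h\geq1\}$, this gives
$$\int Gh^2|\chi|^2\leq2C_0\int G\,e(\chi)+C\int Gh|\chi|^2 .$$
Furthermore $G^{1-b}h=\lambda^\kappa h^{1-\kappa}\leq\lambda^\kappa(1+h)$, where $\kappa=(b-1)/\beta\in(0,1)$. So $\int Gh|\chi|^2\leq C\lambda^\kappa$ by \eqref{eqn:hpsi}. By the choice of $\e$, \eqref{eqn:main} now implies
$$\int\tfrac18\big|\nabla|\chi|\big|^2+V|\chi|^2\leq C\lambda^\kappa+o(1).$$
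As $V\not\equiv0$, the Poincar\'e and Sobolev inequalities yield
$\|\chi\|_{L^{2n/(n-2)}}^2\leq C\lambda^\kappa+o(1)$.

On the other hand, \eqref{eqn:hpsi} shows that the set $\Omega=\{h\leq2C_1\}$ carries at least half of $\int|\psi|^2$, and $\eta=1$ on $\Omega$ by (ii). Therefore
$$\frac12\leq\int_\Omega G^b|\chi|^2\leq\|G^b\|_{L^{n/2}(\Omega)}\big(C\lambda^\kappa+o(1)\big).$$
For fixed $\lambda$, the functions $G$ are uniformly bounded on $\Omega$ and tend to $1$ almost everywhere. Letting $\nu\to\infty$ we obtain $\frac12\leq C\lambda^\kappa$, which is false for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-main}]
We have $\scal_g\geq n(n-1)\geq\sigma_f$ outside $\cS$, and equality holds by Theorem~\ref{thm:extremal}. Thus $\mu_i\mu_j=1$ for $i\neq j$. As $n\geq3$, all $\mu_i$ equal $1$, and $f$ is a local isometry on $M\setminus\cS$.

The closed set $\Sigma=f(\cS)$ is $\mathcal H^{n-2}$-null. So is $f^{-1}(\Sigma)$, because $f$ is a local diffeomorphism outside $\cS$. Hence
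$$f:M\setminus f^{-1}(\Sigma)\to\Sn\setminus\Sigma$$
is a proper local isometry from a connected manifold to a simply connected one, and so it is an isometry. The length distances of these two dense sets are the restrictions of the distances of $g$ and $\gs$. By continuity, $f:M\to\Sn$ is a distance isometry.
\end{proof}

\begin{rem}\label{rem:torus}
No $L^\infty$ metric on $\mathbb T^n$ is smooth with $\scal\geq1$ outside a closed set of Hausdorff dimension at most $d_n$. Indeed, a large finite cover would have a smooth map to $\Sn$ of degree one with $\sigma_f<1$, contrary to Theorem~\ref{thm:extremal}. By Theorem~\ref{intro-example}, this bound is optimal too.
\end{rem}

\section{Examples above the critical dimension}

We first build a local model.

\begin{prop}\label{prop:model}
Let $d_n<d<n-1$. There are a self-similar Cantor set $K\subset B_{3/4}\setminus\overline{B_{1/4}}$ of dimension $d$ and a smooth metric $g_*$ on $\Rn\setminus K$ such that
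\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $g_*$ is uniformly equivalent to $\geu$, and equals $\geu$ outside $B_2$;
\item[(ii)] $\scal_{g_*}\geq0$, and $\scal_{g_*}\geq c_1$ on $B_{3/4}\setminus K$ for some $c_1>0$.
\end{enumerate}
\end{prop}

\begin{proof}
For small $\ell>0$, let $z_1,\dots,z_m$ be a maximal $6\ell$-separated subset of $\partial B_{1/2}$. Then $m$ is comparable to $\ell^{1-n}$. Put
$$s=m^{-1/d},\qquad\kappa=(s/\ell)^{\frac{n-2}2}.$$
Thus $\kappa$ is comparable to $\ell^\gamma$ with $\gamma=\frac{n-2}2\big(\frac{n-1}d-1\big)$. Since $d_n=\frac{(n-1)(n-2)}n$, the assumption on $d$ says exactly that $0<\gamma<1$. Hence
\begin{equation}\label{eqn:kappa}
\kappa\to0\quad\text{and}\quad\kappa/\ell\to\infty\qquad\text{as }\ell\to0 .
\end{equation}
In particular $s<\ell$. Let $\Phi_i(x)=z_i+\ell x$ and $\Psi_i(x)=z_i+sx$, and let $K'$ and $K$ be the attractors of $\{\Phi_i\}$ and $\{\Psi_i\}$ respectively. The Hausdorff and Minkowski dimensions of $K$ equal $\log m/\log(1/s)=d$.

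\medskip
{\it Step 1. A harmonic function.} Let $v$ be the harmonic function on
$\Pi=\overline{B_1}\setminus\bigcup_iB(z_i,\ell)$
which equals $1$ on $\partial B_1$ and $0$ on the small spheres. On any sphere, let $\partial_r$ be the normal derivative pointing away from its center. We claim that
\begin{equation}\label{eqn:v}
\partial_rv\geq c\ \text{ on }\partial B_1,\qquad\partial_rv\leq C\ \text{ on }\partial B(z_i,\ell),
\end{equation}
where $c,C>0$ depend only on $n$. Extended by zero, $v$ is subharmonic on $B_1$. Its maximum $v_0$ over $\overline{B_{1/2}}$ is attained at some $x_0\in\partial B_{1/2}$. On $B_1\setminus B_{1/2}$ we have $v\leq v_0+(1-v_0)k$, where $k$ is the radial harmonic function equal to $0$ on $\partial B_{1/2}$ and $1$ on $\partial B_1$. So $v\leq v_0+C\ell$ on $B_{1/2+7\ell}$. The ball $B(x_0,7\ell)$ contains some $B(z_i,\ell)$, and the mean value inequality gives
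$$v_0\leq(1-7^{-n})(v_0+C\ell).$$
Thus $v_0\leq C\ell$. The first inequality in \eqref{eqn:v} now follows from the comparison with $k$. The second follows from $v\leq C\ell$ on $B(z_i,2\ell)$ and a radial barrier on $B(z_i,2\ell)\setminus B(z_i,\ell)$.

Adding to $v$ a small multiple of the solution of $-\Delta v_1=1$ on $\Pi$ with zero boundary values, we keep \eqref{eqn:v} (with $c/2$ and $2C$) and arrange that $\Delta v<0$ on $\Pi$.

\medskip
{\it Step 2. The conformal factor.} Define a continuous function $u>0$ on $\Rn\setminus K'$ by $u=1$ outside $B_1$,
$$u=\kappa+(1-\kappa)v\ \text{ on }\Pi,\qquad u\circ\Phi_i=\kappa u\ \text{ on }\overline{B_1}\setminus K' .$$
On $\partial B(z_i,\ell)$, the derivative $\partial_ru$ is at least $(1-\kappa)c\kappa/\ell$ from inside and at most $(1-\kappa)C$ from outside. By \eqref{eqn:kappa} we can fix $\ell$ so small that $\partial_ru$ drops strictly across these spheres. It also drops strictly across $\partial B_1$. Near each of these $m+1$ spheres we thus have $u=\min\{u_-,u_+\}$, where $u_\pm$ are smooth extensions from the two sides. Both are strictly superharmonic, except that $u_+=1$ at $\partial B_1$. In a thin neighborhood of the sphere we replace $u$ by
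$$\tfrac12(u_-+u_+)-\tfrac12\varrho(u_--u_+),$$
where $\varrho$ is smooth and convex, and $\varrho(t)=|t|$ outside a tiny interval around $0$. We copy the modifications at the small spheres to all later generations by the maps $\Phi_i$.

The new function $u$ is smooth, positive and superharmonic on $\Rn\setminus K'$, and equals $1$ outside $B_2$. On $\overline{B_{3/4}}\setminus K'$ it satisfies $\Delta u<0$ and $u\circ\Phi_i=\kappa u$. So $\bar g=u^{\frac4{n-2}}\geu$ has non-negative scalar curvature, and on $\overline{B_{3/4}}\setminus K'$ we have
$$\scal_{\bar g}>0,\qquad\Phi_i^*\bar g=\kappa^{\frac4{n-2}}\ell^2\,\bar g=s^2\bar g .$$

\medskip
{\it Step 3. Change of coordinates.} We define a diffeomorphism $\Theta:\Rn\setminus K\to\Rn\setminus K'$. It is the identity outside $\bigcup_iB(z_i,2\ell)$. It maps $B(z_i,2\ell)\setminus B(z_i,s)$ radially onto $B(z_i,2\ell)\setminus B(z_i,\ell)$, agreeing with the identity near the outer sphere and with $\Phi_i\circ\Psi_i^{-1}$ near the inner one. On the rest it is determined by the rule $\Theta\circ\Psi_i=\Phi_i\circ\Theta$ on $\overline{B_1}\setminus K$.

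The metric $g_*=\Theta^*\bar g$ satisfies $\Psi_i^*g_*=s^2g_*$ on $\overline{B_{3/4}}\setminus K$, and so does $\geu$. This set is covered by the images of the compact set $\overline{B_{3/4}}\setminus\bigcup_i\Psi_i(B_{3/4})$ under compositions of the $\Psi_i$. On that compact set, $g_*$ is smooth with positive scalar curvature. Since $s<1$, (i) and (ii) follow.
\end{proof}

\begin{rem}\label{rem:mass}
Making $u$ constant outside a ball is Lohkamp's device \cite{Lohkamp}. If instead we take $u=1+t(1-|x|^{2-n})$ outside $B_1$, with $t>0$ small, then $g_*$ has a Schwarzschild end of negative mass. So the positive mass theorem fails for $L^\infty$ metrics on $\Rn$ with singular sets of any Minkowski dimension in $(d_n,n-1)$. As it holds below $d_n$ by \cite{KWW}, the threshold asked for in that paper is $d_n$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{intro-example}]
Let $R$ be large. The constants below do not depend on $R$, and balls refer to $R^2g_0$. Take a maximal $8$-separated set $\{p_j\}$. Using normal coordinates at the $p_j$, define a metric $g'$ which equals $g_*$ on each $B(p_j,2)$, equals $R^2g_0$ outside $\bigcup_jB(p_j,3)$, and interpolates between $\geu$ and $R^2g_0$ by a fixed cut-off function in between. Let $\cS$ be the union of the copies of $K$. Then $g'$ is uniformly equivalent to $R^2g_0$. Choose a smooth function $0\leq V\leq c_1$ which is supported in $\bigcup_jB(p_j,\frac34)$ and equals $c_1$ on $\bigcup_jB(p_j,\frac14)$. As $R\to\infty$ we have $\scal_{g'}\geq V-o(1)$ uniformly on $M\setminus\cS$.

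Let $u\in W^{1,2}(M)$ solve
$$\mathcal Lu:=-\frac{4(n-1)}{n-2}\Delta_{g'}u+Vu=1 .$$
It is continuous on $M$ and smooth outside $\cS$, and $u\geq c_1^{-1}$ by the maximum principle. We claim that $\bar u=\max u\leq C$. The function $\bar u-u\geq0$ vanishes at a point of some $B(p_j,8)$ and satisfies
$$\mathcal L(\bar u-u)=V\bar u-1\geq-1 .$$
By the weak Harnack inequality, $\|\bar u-u\|_{L^1(B(p_j,8))}\leq C$. We test the equation with a fixed bump function supported in $B(p_j,\frac14)$, where $g'$ is a fixed smooth metric, and obtain $\bar u\leq C$.

The metric $g''=u^{\frac4{n-2}}g'$ therefore satisfies $g''\geq c_2R^2g_0$ and, for large $R$,
$$\scal_{g''}=u^{-\frac{n+2}{n-2}}\big(1+(\scal_{g'}-V)u\big)\geq c_3>0$$
outside $\cS$. Then $g=(c_2R^2)^{-1}g''$ is an $L^\infty$ metric with $g\geq g_0$ and $\scal_g\geq c_2c_3R^2$. This exceeds $A$ when $R$ is large.
\end{proof}

\begin{rem}\label{rem:finite}
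Delete the balls $\overline{B(p_j,\frac34)}$ and push $g$ forward by a fixed radial Lipschitz diffeomorphism $B_1\setminus\overline{B_{3/4}}\to B_1\setminus\{0\}$ which is the identity near $\partial B_1$. After multiplying by a constant independent of $R$, we get smooth metrics on $M\setminus\{p_j\}$ which dominate $g_0$ and have scalar curvature at least $cR^2$. So without the $L^\infty$ assumption, Llarull's theorem fails on the complement of suitable finite subsets of $\Sn$. Compare the examples on tori in \cite[Section 8]{LiMantoulidis}.
\end{rem}

\appendix

\section{Variant of Llarull's index argument}

Here we record the topological input, which involves only smooth data on a closed manifold. The even dimensional case is based on \cite{Llarull}. The odd dimensional case uses the spectral flow argument of Li-Su-Wang \cite{LiSuWang}, see also Shi \cite{Shi}.

\begin{prop}\label{prop:index}
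Let $O\subset\Sn$ be a small open ball. There is $C=C(n,O)$ with the following property. Let $(M^n,g)$ be a smooth closed connected spin manifold, $f:M\to\Sn$ a smooth map of non-zero degree, and $H$ a smooth function on $M$. Then there are $E_0,E_1,\tau$ as in Section~\ref{sec:conf} such that
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $E_0$ is trivial with the trivial connection, $\tau$ is unitary outside $f^{-1}(O)$, and $|\nabla\tau|\leq C|\mathrm df|$;
\item[(ii)] $\cR\geq\frac14(\scal_g-\sigma_f)$;
\item[(iii)] $D+HJ$ has non-trivial kernel.
\end{enumerate}
\end{prop}

\begin{proof}
We construct the data on $\Sn$ and pull them back by $f$. In both cases below, the curvature of $E_1$ on $\Sn$ satisfies $|R^{E_1}(X,Y)|\leq\frac12|X||Y|$. The twisting term of the Lichnerowicz formula is
$$\frac12\sum_{i\neq j}\cl(e_i)\cl(e_j)\otimes R^{E_1}(\mathrm df(e_i),\mathrm df(e_j)).$$
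In a frame of singular vectors of $\mathrm df$ we see that its norm is at most $\frac14\sigma_f$, which gives (ii).

\medskip
{\it Case 1. $n$ is even.} Let $E_1$ be the positive half-spinor bundle of $\Sn$, and let $E_0$ be trivial of the same rank. Let $\tau$ be a unitary trivialization of $E_1$ away from the center of $O$, multiplied by a cut-off function which vanishes near that center and equals $1$ outside $O$. Grade $W$ by chirality on the first summand and by the opposite chirality on the second. Then $D$ and $J$ are odd, and $D+HJ$ has the same index as $D$. By the Atiyah-Singer theorem this index is
$$\int_M\hat A(M)\,f^*(\operatorname{ch}E_1-\operatorname{ch}E_0)=\pm\deg f\neq0 .$$

\medskip
{\it Case 2. $n$ is odd.} Clifford multiplication between the half-spinor spaces of $\mathbb R^{n+1}$ defines a map $u:\Sn\to U(r)$, $r=2^{(n-1)/2}$. The form $\alpha=u^{-1}\mathrm du$ satisfies $|\alpha(X)|=|X|$. Let $E_0,E_1$ be trivial of rank $r$, and give $E_1$ the connections $\mathrm d+s\alpha$, $s\in[0,1]$. Their curvature is $(s^2-s)[\alpha(X),\alpha(Y)]$, which obeys the required bound. The Dirac operators on $M$ twisted by the pulled back connections have spectral flow $\pm\deg f$, see \cite{Getzler} and \cite[Section 3]{LiSuWang}.

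On the complement of the center of $O$, choose a smooth homotopy of unitary maps from $1$ to $u^{-1}$. Multiplying it by the cut-off function of Case 1, we get maps $\tau_s$ with $\tau_1=u^{-1}\tau_0$, for which (i) holds uniformly in $s$. For every $t\in[0,1]$, the operators $D_s+tHJ_s$ at $s=0$ and $s=1$ are conjugate under $(u\circ f)\oplus1$. So the spectral flow of $s\mapsto D_s+tHJ_s$ does not depend on $t$, and it equals $\pm\deg f\neq0$. Hence $D_s+HJ_s$ has a kernel for some $s$.
\end{proof}

\end{document}
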